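\documentclass[12pt,centertags,oneside]{amsart}
\usepackage{amsmath,amsthm,amssymb,mathrsfs,hyperref}
\usepackage[a4paper,width=16.2cm,top=3cm,bottom=3cm]{geometry}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}

\newcommand{\C}{\mathbb{C}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\G}{\mathbb{G}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Rc}{\mathscr{R}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\td}{td}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\st}{st}

\title[Exponential-algebraic closedness on abelian varieties]{Algebraic flows and exponential-algebraic closedness on abelian varieties without repeated factor}
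\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove the exponential-algebraic closedness conjecture for every abelian variety whose simple factors are pairwise non-isogenous: a free and rotund variety meets the graph of the exponential map in a Zariski dense set. As a consequence, a dimension count decides when an algebraic flow meets all translates of a subvariety. The equations are solved block by block on large polydiscs, and a lattice point count keeps the solutions generic.
\end{abstract}

\maketitle

\noindent
{\bf MSC 2020:} 14K20, 32H30, 11J89, 03C64.

\medskip\noindent
{\bf Keywords:} algebraic flow, exponential-algebraic closedness, Ax--Schanuel theorem.

\section{Introduction}\label{s:intro}

Let $\T=\E/\Gamma$ be a complex abelian variety of dimension $n$, with Lie algebra $\E$, period lattice $\Gamma$ and exponential map $\pi:\E\to\T$. The image by $\pi$ of an irreducible algebraic subset of $\E$ is called an {\it algebraic flow}. Its Zariski closure is known from the work of Ax \cite{Ax}. Its usual closure was determined by Ullmo--Yafaev \cite{UY} for curves and by Peterzil--Starchenko \cite{PS} in general; Dinh--Vu \cite{DV} obtained these results with currents. So we know which subvarieties of $\T$ a flow approaches. In this paper, we study which ones it meets.

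The expected answer is part of the exponential-algebraic closedness conjecture. It is due to Zilber \cite{Zilber} for the multiplicative group; see Bays--Kirby \cite{BK} and Aslanyan--Kirby--Mantova \cite{AKM} for abelian varieties. Let $V$ be an irreducible algebraic subvariety of $\E\times\T$. For an abelian subvariety $B$ with Lie algebra $\F$, consider the image of $V$ in $(\E/\F)\times(\T/B)$. One says that $V$ is {\it rotund} if this image has dimension at least $\dim\T/B$ for every $B$. One says that $V$ is {\it free} if, for $B\neq\T$, neither of the maps $V\to\E/\F$ and $V\to\T/B$ is constant. The conjecture predicts that a free and rotund variety contains a point of the form $(z,\pi(z))$.

We say that $\T$ has {\it no repeated factor} if it is isogenous to a product of pairwise non-isogenous simple abelian varieties. Our main result settles the conjecture for all such $\T$, see also Theorem \ref{t:core}.

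\begin{theorem}\label{t:main-1}
Let $\T=\E/\Gamma$ be an abelian variety with no repeated factor. Let $V$ be a free and rotund irreducible subvariety of $\E\times\T$. Then the points $(z,\pi(z))$ which belong to $V$ are Zariski dense in $V$.
\end{theorem}

There is no further condition on $V$, on the periods or on the endomorphisms of $\T$. For arbitrary abelian varieties, the conjecture was proved by Aslanyan--Kirby--Mantova \cite{AKM} when $V$ dominates $\E$, and by Gallinaro \cite{Ga1} when $V$ is the product of a linear space and a subvariety of $\T$. For the multiplicative group, the same two cases are due to Brownawell--Masser \cite{BM} and Gallinaro \cite{Ga2}, and Mantova--Masser \cite{MM} treated the case where the projection of $V$ to $\E$ is a curve.

Theorem \ref{t:main-1} allows non-linear projections of any dimension and arbitrarily nested exponentials. For example, let $\wp_1,\ldots,\wp_4$ be the Weierstrass functions of pairwise non-isogenous elliptic curves. Then the solutions of
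$$\wp_1(s)+\wp_2(st)=t,\qquad \wp_3\big(t^2+\wp_1(s)\big)\,\wp_4(s^3+t)=1$$
are Zariski dense in $\C^2$. Indeed, the associated fourfold is free, and it is rotund because the first three arguments and the value of $\wp_4$ are algebraically independent on it. For flows, we obtain the following statement.

\begin{theorem}\label{t:main-2}
Let $\T$ be as in Theorem \ref{t:main-1}. Let $X\subset\E$ and $W\subset\T$ be irreducible algebraic subsets such that neither $\pi(X)$ nor $W$ lies in a translate of a proper abelian subvariety. Then $\pi(X)+W=\T$ if and only if $X\times W$ is rotund. In this case, $\pi(X)\cap W$ is Zariski dense in $W$ and $X\cap\pi^{-1}(W)$ is Zariski dense in $X$.
\end{theorem}

We do not prove the conjecture for abelian varieties with a repeated factor, nor for the multiplicative group. The obstacle in the first case is described at the end of Section \ref{s:proof}.

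Here is the plan of the proof. There is one exponential equation for each simple factor of $\T$. We construct large polydiscs on which some of these equations hold. A submodular function, built from the dimensions of projections and from the directions in which the coordinates move, selects the next block of equations. After suitable changes of variables, this block is close to the intersection of a linear flow with a subvariety, which we study in Section \ref{s:linear}. The construction is given in Section \ref{s:sheets}. A block may leave us no choice at all, and we must then show that its solution is still generic. This follows from an inequality of Schanuel type proved in Section \ref{s:schanuel}.

The scheme of passing to a limit system and coming back by the Ax--Schanuel and Rouch\'e theorems is used by Gallinaro \cite{Ga1,Ga2}, and by Aslanyan \cite{As} in his recent proof of the modular version of the conjecture. Our use of minimal tight sets imitates a classical proof of the Hall--Rado theorem \cite{Rado}. Section \ref{s:schanuel} adapts the counting method of Bombieri--Pila \cite{BP} and Pila--Wilkie \cite{PW}, in the spirit of Habegger--Pila \cite{HP} and Habegger \cite{Ha}.

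\medskip\noindent
{\bf Notation.} Until the proof of Theorem \ref{t:main-1}, we have $\T=\T_1\times\cdots\times\T_m$, where the $\T_j=\E_j/\Gamma_j$ are simple, pairwise non-isogenous and of dimension $n_j$. For $J\subset\{1,\ldots,m\}$ with complement $J^c$, let $\E_J,\Gamma_J,\T_J$ be the products over $j\in J$ and put $n_J:=\dim\T_J$. By Poincar\'e's reducibility theorem, the $\T_J$ are the only abelian subvarieties of $\T$.

Points of $\E\times\T$ are written $(z,y)$, and their projections $(z_J,y_J)$. If $Y$ is a variety mapping to $\E$, $\T$ or $\E\times\T$, then $Y_J$ is the Zariski closure of the corresponding projection. Thus, $V$ is rotund if $\dim V_J\geq n_J$ for all $J$, and free if no $z_j$ and no $y_j$ is constant on $V$.

We fix linear coordinates $x_1,\ldots,x_n$ on $\E$ such that each $x_a$ is a function on a single factor $\E_{j(a)}$. We call $a$ an {\it index of $J$} if $j(a)\in J$. The algebraic $1$-forms
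$$\omega_a:=z^*(dx_a)-y^*(dx_a)$$
on $\E\times\T$ vanish on the graph of $\pi$. We write $x_a$ for $x_a\circ z$, $\td$ for the transcendence degree and $\D(R)$ for the disc $\{|s|<R\}$.

\section{Linear flows and algebraic subvarieties}\label{s:linear}

The results of this section will also be applied to the varieties $\T_J$ in place of $\T$. We start with the Ax--Schanuel theorem.

\begin{theorem}[Ax]\label{t:Ax}
Let $M$ be a connected complex manifold and let $w:M\to\E$ and $f:M\to\C^p$ be holomorphic maps. Let $Q$ be the set of $j$ such that $w_j$ is constant. Then
$$\td_\C(w,\pi\circ w,f)\geq n_{Q^c}+\rank(w,f),$$
where the last term is the maximal rank of the differential of $(w,f)$.
\end{theorem}

Note that $\T_{Q^c}$ is the smallest abelian subvariety having a translate which contains $\pi(w(M))$. So for $p=0$, this is the theorem of \cite{Ax}, see also \cite[Th.\,3.8]{Kirby}. The general case follows, since adding $f$ increases the transcendence degree at least as much as the rank. The next consequence is well known.

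\begin{lemma}\label{l:rank}
Let $Y$ be an irreducible complex variety with a morphism to $\E\times\T$. Then the rank of the family $\omega_1,\ldots,\omega_n$ at a general point of $Y$ is $\min_Q(\dim Y_Q+n_{Q^c})$.
\end{lemma}
\proof
The forms whose index is an index of $Q$ come from $Y_Q$. So the rank is at most the above minimum. Conversely, let $M$ be the germ, at a general point, of a fibre of a local branch of $z-\pi^{-1}(y)$. Let $Q$ be the set of $j$ such that $y_j$, and hence $z_j$, is constant on $M$. The Zariski closure of $M$ has dimension at most $\dim Y-\dim Y_Q$. By Theorem \ref{t:Ax}, applied with affine coordinates $f$ on $Y$, it has dimension at least $n_{Q^c}+\dim M$. Since the rank is $\dim Y-\dim M$, we get the result.
\endproof

The following proposition refines Gallinaro's theorem \cite{Ga1} in our setting. It is important for us that $Z$ may lie in a translate of a proper abelian subvariety.

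\begin{proposition}\label{p:linear}
Let $\F$ be a complex subspace of dimension $c$ of $\E$ with $\F_j\neq0$ for every $j$, and let $\G$ be the closure of $\pi(\F)$. Let $Z\subset\T$ be a closed irreducible subvariety of dimension $n-c$ which is transverse to $\F$ at some smooth point. Then, for every $\alpha\in\T$, the set $Z\cap(\alpha+\G)$ is not contained in a countable union of proper subvarieties of $Z$.
\end{proposition}
\proof
We first show that $Z+\pi(\F)=\T$. Let $\widehat Z$ be a resolution of $Z$ and let $\Phi:\widehat Z\times\F\to\T$ be the sum map. Let $P_R\subset\F$ be a real cube whose side is a large integer $R$. For almost every $\beta\in\T$, the number $N_R(\beta)$ of preimages of $\beta$ in $\widehat Z\times P_R$ is the topological degree at $\beta$, because $\Phi$ is holomorphic. By transversality, the mean value of $N_R$ is $\kappa R^{2c}$ with $\kappa>0$.

For almost every pair $\beta,\beta'$, a shortest segment from $\beta$ to $\beta'$ is transverse to the restrictions of $\Phi$ to all faces. So $|N_R(\beta)-N_R(\beta')|$ is at most the number of preimages of this segment in $\widehat Z\times\partial P_R$. The boundary $\partial P_R$ consists of $O(R^{2c-1})$ unit cubes. Each of them contributes the isolated points of a member of a fixed compact subanalytic family, and hence a bounded number of points. Therefore, $N_R>0$ almost everywhere when $R$ is large. The compact set $Z+\pi(P_R)$ is then equal to $\T$.

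It follows that $\big(Z\cap(\alpha+\G)\big)+\pi(\F)=\alpha+\G$. Let $\mathfrak g\subset\E$ be the real Lie algebra of $\G$. Stratify $Z\cap(\alpha+\G)$ and apply Sard's theorem. We get a germ of a real analytic manifold $M\subset Z\cap(\alpha+\G)$ whose tangent spaces, together with $\F$, span $\mathfrak g$. By Baire's theorem, it is enough to prove that the Zariski closure $Z'$ of $M$ is $Z$.

Lift the inclusion of $M$ to a map $w:M\to\E$ and extend $w$ holomorphically to a complexification of $M$. It takes values in a translate of $\F':=\mathfrak g+i\mathfrak g$ and has rank at least $\dim\F'-c$. Let $Q$ be the set of $j$ with $w_j$ constant. Then $\mathfrak g$ and $\F$ have the same projection to $\E_Q$. So $\pi(\F_Q)$ is closed, and it is an abelian subvariety of $\T_Q$. The hypothesis on $\F$ gives $\F_Q=\E_Q$. Hence, $w$ takes values in a translate of $\F'\cap\E_{Q^c}$, which has dimension $\dim\F'-n_Q$. By Theorem \ref{t:Ax},
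$$\dim Z'+\dim\F'-n_Q\geq n_{Q^c}+\dim\F'-c.$$
Thus, $\dim Z'\geq n-c$ and $Z'=Z$.
\endproof

An irrational subspace may be extremely close to rational ones at some scales. We need to know that this does not happen at all scales.

\begin{lemma}\label{l:scale}
Let $\F$ be a complex subspace of dimension $c$ of $\E$ such that $\pi(\F)$ is not closed. Let $M_\rho$ be the real span of the vectors $\gamma\in\Gamma$ with $|\gamma|\leq\rho$ and $\dist(\gamma,\F)\leq\rho^{-2n}$. Then $\dim_\R M_\rho<2c$ for arbitrarily large integers $\rho$.
\end{lemma}
\proof
We have $c<n$. The wedge product of $2c+1$ of the vectors defining $M_\rho$ and $M_{2\rho}$ has norm $O(\rho^{2c-2n})$ and belongs to a lattice. So it vanishes for $\rho$ large, and $\dim(M_\rho+M_{2\rho})\leq 2c$. If the lemma is false, then $M_\rho$ is a fixed rational space $M$ of dimension $2c$ when $\rho$ is a large power of $2$. The wedge product of $2c$ independent generators of $M_\rho$ has norm bounded from below, and its distance to the line $\bigwedge^{2c}_\R\F$ tends to $0$. Hence $M=\F$, which is a contradiction.
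\endproof

\section{A Schanuel type inequality at infinity}\label{s:schanuel}

It is convenient to replace sequences by elements of an ultrapower ${}^*\C$, taken along a non-principal ultrafilter on the integers, see \cite{Go}. We write $\st(x)$ for the standard part of a finite element, and $x\approx x'$ if $x-x'$ is infinitesimal. We use the transfer principle, countable saturation and overspill. Constants such as $C$ and $\epsilon$ are standard.

Fix an infinite positive integer $r$. An element is {\it moderate} if its modulus is at most $r^C$ for some $C$. It is {\it negligible} if its modulus is at most $r^{-C}$ for all $C$.

Fix also a countable algebraically closed field $k_0\subset\C$ over which the $\T_j$ and their forms $dx_a$ are defined. Let $\R_0$ be the real ordered field expanded by the restrictions of $\pi$ to closed balls of integer radius, and by constants for the real and imaginary parts of the elements of $k_0$ and of the coordinates of the periods. This structure has a countable language and its definable sets are globally subanalytic. So it is o-minimal and polynomially bounded \cite{vdD1}. The word {\it definable} refers to $\R_0$, and we use the basic theory from \cite{vdD2}. A set is {\it arithmetic} if it can be defined with the single parameter $r$ in the ultrapower of $(\R_0,\Z)$. There are only countably many arithmetic sets.

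\begin{definition}\rm
Let $\epsilon>0$. A point of ${}^*\T_J$ is {\it $\epsilon$-sparse} if it is at negligible distance from $\pi(S)$ for some arithmetic set $S\subset{}^*\E_J$ of internal cardinality at most $r^\epsilon$.
\end{definition}

Since $\R_0$ is polynomially bounded, the ring of moderate real numbers is the convex hull of the elementary substructure generated by $r$. By van den Dries--Lewenberg \cite[Th.\,2.12]{vdDL}, this ring contains an elementary substructure $\Rc$, with $r\in\Rc$, such that every moderate real number $x$ is at negligible distance from a unique element $\widetilde x$ of $\Rc$. We extend the ring homomorphism $x\mapsto\widetilde x$ to complex numbers and to points of $\T$. Positive elements of $\Rc$ are not negligible. So if a map is definable over $\Rc$ and continuous at a point of $\Rc^p$, then a negligible change of this point, within the domain, gives a negligible change of the value.

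Here is the main result of this section.

\begin{proposition}\label{p:schanuel}
Let $z\in{}^*\E_Q$ be moderate and put $y:=\pi(z)$. Then, for every $\epsilon>0$, there is a possibly empty set $Q'\subset Q$ such that $y_{Q'}$ is $\epsilon$-sparse and
$$\td_{k_0}(\widetilde z_{Q'},\widetilde y_{Q'})-n_{Q'}\leq\td_{k_0}(\widetilde z,\widetilde y)-n_Q.$$
\end{proposition}

We need two lemmas. The first one is the determinant method, which tolerates small errors, see also \cite{Ha}.

\begin{lemma}\label{l:BP}
Let $(S_t)$ be a definable family of subsets of $(-1,1)^{d+1}$ of dimension at most $d$, and let $\epsilon>0$. Then there are constants $D,C$ with the following property. For every $t$ and every integer $N\geq C$, the points $\ell\in\Z^{d+1}$ with $\dist(\ell/N,S_t)\leq N^{-C}$ lie in the union of the zero sets of at most $N^\epsilon$ non-zero integer polynomials, of degree at most $D$ and with coefficients bounded by $N^C$.
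\end{lemma}
\proof
The case $d=0$ is clear. Otherwise, let $\mu$ be the number of monomials of degree at most $D$ in $d+1$ variables. By the parametrization theorem of \cite{PW}, for any given order, $S_t$ is the union of a bounded number of images of maps from $(0,1)^d$ whose derivatives up to this order are bounded by $1$. Cut $(0,1)^d$ into cubes of side about $\sigma:=N^{-\epsilon/2d}$.

Evaluate the monomials at $\mu$ points in the image of one cube. If the order is large enough, Taylor's formula shows that the determinant is $O(\sigma^B)$ with $B\geq c_d\mu^{1+1/d}$, where $c_d>0$ only depends on $d$, see \cite{BP,PW}. At nearby points $\ell/N$, the determinant is $O(\sigma^B+N^{-C})$ and belongs to $N^{-D\mu}\Z$. Since $\mu^{1/d}/D$ tends to infinity with $D$, it vanishes when $D$ and then $C$ are large. So the points attached to one cube lie on one hypersurface. Cramer's rule gives an equation with integer coefficients of the required size.
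\endproof

For tuples $x,x'$ in $\Rc$, let $\dim(x/x')$ be the smallest dimension of a set which is definable over $x',r$ and contains $x$.

\begin{lemma}\label{l:transport}
Let $b$ be a moderate real tuple and let $x$ be a tuple in $\Rc$ with $\dim(x/\widetilde b)=d$. Then $x$ is at negligible distance from a set of dimension at most $d$ which is definable over $b,r$. If $d=0$, this set can be taken to be a point.
\end{lemma}
\proof
Write $x=f(\widetilde b,u)$, where $f$ is definable over $r$ and $u\in\Rc^d$ satisfies $\dim(u/\widetilde b)=d$. By cell decomposition, $f$ is continuous on a cell containing $(\widetilde b,u)$ which is open in $\mathscr C\times\Rc^d$ for some cell $\mathscr C$. Both cells are definable over $r$. Choose, definably in $b,r$, a point $b'$ of the closure of $\mathscr C$ nearest to $b$. Then $b'-\widetilde b$ is negligible. As cells are locally closed, $b'$ belongs to $\mathscr C$. So $f(b',u)$ is defined and is at negligible distance from $x$. We take the image of $f(b',\cdot)$.
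\endproof

\proof[{\bf Proof of Proposition \ref{p:schanuel}}]
Write $z=w+\gamma(\ell)$, where $w$ lies in a fixed closed ball and $\gamma(\ell)$ is the period whose coordinates in a basis of $\Gamma_Q$ are the moderate integers $\ell=(\ell_1,\ldots,\ell_{2n_Q})$.

\medskip\noindent
{\bf Claim.} There is a tuple $b$ of moderate integers, belonging to an arithmetic set of cardinality at most $r^\epsilon$, such that $\td_{\Q(\widetilde b)}(\widetilde\ell)\leq\dim(\widetilde\ell/\widetilde b)$.

\medskip
We start with the empty tuple. Suppose that $b$ belongs to an arithmetic set $S$ and that $d:=\dim(\widetilde\ell/\widetilde b)$ is less than the transcendence degree. Choose $d+1$ coordinates $\ell'$ of $\ell$ such that $\widetilde\ell'$ is algebraically independent over $\Q(\widetilde b)$. By Lemma \ref{l:transport}, $\ell'$ is at negligible distance from the member with parameters $(b,r)$ of a definable family of sets of dimension at most $d$.

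Rescale by a power $N$ of $r$ and apply Lemma \ref{l:BP}. To each element of $S$, we attach a list of at most $r^{\epsilon/2n}$ integer polynomials as in that lemma. Taking the list with the least integer code makes this choice arithmetic. One of the polynomials attached to $b$ vanishes at $\ell'$, and we add its coefficients to $b$. Since non-zero integers are not negligible, we get a non-trivial algebraic relation for $\widetilde\ell'$. So the transcendence degree drops, while the cardinality of $S$ is multiplied by at most $r^{\epsilon/2n}$. The claim follows after at most $2n$ steps.

Let $Q'$ be the set of $j\in Q$ such that $\dim(\widetilde w_j/\widetilde b)=0$. By Lemma \ref{l:transport} with $d=0$, the point $y_{Q'}$ is $\epsilon$-sparse.

Let $Y\subset\E_Q\times\T_Q$ be the locus of $(\widetilde z,\widetilde y)$ over $k_0$. Let $Y^0$ be a dense open subset, defined over $k_0$, on which the fibres of $Y\to Y_{Q'}$ have dimension $\dim Y-\dim Y_{Q'}$. Put $d:=\dim(\widetilde\ell/\widetilde b)$. We can find a cell $M$, definable over $\widetilde b,r$ and containing $(\widetilde\ell,\widetilde w)$, with the following properties:
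\begin{enumerate}
\item[(1)] the point $(w+\gamma(\ell),\pi(w))$ belongs to $Y^0$ for all $(\ell,w)\in M$;
\item[(2)] $w_j$ is constant on $M$ for $j\in Q'$, and nowhere locally constant for $j\notin Q'$;
\item[(3)] the image of $M$ by $\ell$ has dimension $d$ and lies in a complex algebraic set of dimension at most $d$.
\end{enumerate}
For (2), take $M$ of minimal dimension and note that a definable function takes only finitely many values on the set where it is locally constant. Property (3) comes from the claim.

These are first order conditions on the parameters. So they also hold for a cell $M$ with parameters in $\R$. Choose an analytic germ of this cell on which $\ell$ has rank $d$, and complexify it. From now on, $\ell$, $w$, $z:=w+\gamma(\ell)$ and $y:=\pi(w)$ denote holomorphic maps on this complexification. Theorem \ref{t:Ax} gives
$$\td_\C(z,y,\ell)=\td_\C(w,y,\ell)\geq n_Q-n_{Q'}+d.$$
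The field $\C(\ell)$ has transcendence degree at most $d$ and contains the coordinates of $z_{Q'}$ and $y_{Q'}$. Therefore, $(z,y)$ has transcendence degree at least $n_Q-n_{Q'}$ over $\C(z_{Q'},y_{Q'})$. By (1), we obtain $\dim Y-\dim Y_{Q'}\geq n_Q-n_{Q'}$, which is the desired inequality.
\endproof

\section{Large polydiscs of partial solutions}\label{s:sheets}

In this section, $V$ is an irreducible subvariety of $\E\times\T$ defined over $k_0$, and $K:=k_0(V)$ is its function field. We work under two hypotheses. The general case will be reduced to this one in Section \ref{s:proof}.

\medskip\noindent
{\bf (H0)} The variety $V$ is rotund and has dimension $n$.

\medskip\noindent
{\bf (H1)} Among the non-empty sets $J$ with $\dim V_J=n_J$, there is one, denoted by $J_0$, which is contained in all the others. Moreover, $V_{J_0}$ is free.

\medskip\noindent
{\bf Tame maps and sheets.} Let $k$ be a field with $k_0\subset k\subset K$. Let $I$ be a finite set and let $R$ be infinite. A {\it tame map} for $k$ is a $k_0$-algebra homomorphism $f\mapsto f^\phi$ from $k$ to the internal holomorphic functions on $\D(R)^I$ such that, for every non-zero $f\in k$,
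\begin{equation}\label{e:tame}
f^\phi(0)\text{ is moderate}\qquad\text{and}\qquad f^\phi(s)/f^\phi(0)\approx1\quad\text{for all }s\in\D(R)^I.
\end{equation}
We view it as a holomorphic map $\phi$ into any model of $k$, which avoids all proper subvarieties defined over $k_0$. If $I$ is empty, the polydisc is a point.

Applying \eqref{e:tame} to $1/f$, we see that $f^\phi(0)$ is not negligible. Also, a $k$-point of a projective space gives a map on $\D(R)^I$ whose standard part is constant. We can always {\it recentre} $\phi$, that is, restrict it to a smaller polydisc of infinite radius and move the origin to the centre of this polydisc.

\begin{lemma}\label{l:extension}
Let $k'$ be a finite extension of $k$. Then a tame map for $k$ lifts to $k'$, through any given point above $\phi(0)$, and the lift is tame on $\D(\sqrt R)^I$.
\end{lemma}
\proof
The extension is given by a finite \'etale cover of a model of $k$. So the lift exists. Let $f\in k'$ be non-zero, with minimal polynomial $\sum p_iX^i$. At each point, two non-zero terms of $\sum p_i^\phi(f^\phi)^i=0$ have moduli within a fixed standard ratio. So $\log|f^\phi|$ stays at finite distance from the finite set of numbers $(i-i')^{-1}\log|p_{i'}^\phi(0)/p_i^\phi(0)|$. By connectedness, its oscillation is finite, and $f^\phi(0)$ is moderate. The Schwarz lemma then gives $f^\phi(s)/f^\phi(0)=1+O(|s|/R)$.
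\endproof

Consider now a set $J\subset\{1,\ldots,m\}$, a set $I$ of indices of $J^c$, a field $k$ which is algebraically closed in $K$ and contains $k_0(z_J,y_J,(x_b)_{b\in I})$, and a tame map $\phi$ for $k$ on $\D(R)^I$. Assume that:

\medskip\noindent
{\bf (S1)} the forms $\omega_a$, for $a$ an index of $J$, and $dx_b$, for $b\in I$, are a basis of $\Omega_{k/k_0}$;

\medskip\noindent
{\bf (S2)} $y_J^\phi=\pi(z_J^\phi)$, and $x_b^\phi(s)=x_b^\phi(0)+s_b$ for $b\in I$.

\medskip
So $J$ is the set of equations already solved. Let $\partial_b$, for $b\in I$, be the derivations of $k$ dual to the $dx_b$ in the basis (S1). By (S2), we have $\partial f^\phi/\partial s_b=(\partial_bf)^\phi$. Denote by $\nabla f$ the gradient of $f^\phi$ at $0$. If $x_a$ belongs to $k$, define its {\it direction} by
$$v_a:=\st\Big({\nabla x_a\over\max(1,|\nabla x_a|)}\Big)\in\C^I.$$
We regard $v_a$ as a linear form in $s$. By \eqref{e:tame}, it does not change when we recentre. For $H\subset J^c$, let $U_H$ be the span of the $v_a$ such that $a$ is an index of $H$ and $x_a\in k$. Define
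$$\Delta(H):=\dim U_H+\td_k(z_H,y_H)-n_H.$$
We say that $(J,I,k,\phi)$ is a {\it sheet} if, in addition to (S1) and (S2),

\medskip\noindent
{\bf (S3)} $\Delta(H)\geq0$ for every $H\subset J^c$.

\medskip
By (H0), there is an {\it initial sheet}, with $J=I=\varnothing$ and $k=k_0$. A sheet $(J',I',k',\phi')$ {\it lies over} $(J,I,k,\phi)$ if $k\subset k'$ and there is a holomorphic map $\sigma$ between the polydiscs such that $f^{\phi'}=f^\phi\circ\sigma$ for all $f\in k$.

Call $H$ {\it tight} if $\Delta(H)=0$. Since $U_{J^c}=\C^I$ and $\td_{k_0}k=n_J+|I|$, the set $J^c$ is tight. In the rest of this section, we fix a sheet with $J^c\neq\varnothing$ and a minimal non-empty tight set $H$.

\begin{lemma}\label{l:tight}
Let $H'$ be a tight set which does not contain $H$. Then $U_H\cap U_{H'}=0$, and the tuples $(z_H,y_H)$ and $(z_{H'},y_{H'})$ are algebraically independent of each other over $k$.
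\end{lemma}
\proof
The first two terms of $\Delta$ are submodular and the last one is additive. Hence
$$\Delta(H\cap H')+\Delta(H\cup H')\leq\Delta(H)+\Delta(H')=0.$$
By (S3), both terms on the left vanish, and $H\cap H'=\varnothing$ by minimality. So equality holds in both submodular inequalities. This is the assertion.
\endproof

\noindent
{\bf Adding and exchanging variables.} The next two operations prepare the block $H$.

\begin{lemma}\label{l:add}
Let $a$ be an index of $H$ with $x_a\notin k$. Then there is a sheet $(J,I\cup\{a\},k',\phi')$ lying over the given one. We have $x_a^{\phi'}(0)\in r\C$, and the new radius is $\min(R,\sqrt r)^{1/2}$.
\end{lemma}
\proof
The element $x_a$ is transcendental over $k$. For a non-zero $P\in k[X]$, divide the polynomial $P^\phi(0)(rX)$ by a coefficient of largest modulus and take the standard part. We obtain countably many non-zero complex polynomials. Choose $t\in\C$ which is a root of none of them, and put $x_a^{\phi'}:=rt+s_a$ for $|s_a|<\sqrt r$. This defines a tame map for $k(x_a)$. By Lemma \ref{l:extension}, it lifts to the algebraic closure $k'$ of $k(x_a)$ in $K$. Properties (S1) and (S2) are clear.

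The old directions are unchanged, and we have the new direction $v_a=ds_a$. For any $H'$, the transcendence degree in $\Delta(H')$ drops by at most $1$. If $j(a)\in H'$, the new direction compensates for this loss. If $j(a)\notin H'$ and $H'$ is tight, there is no loss by Lemma \ref{l:tight}. In the remaining case, we had $\Delta(H')\geq1$. So (S3) holds.
\endproof

\begin{lemma}\label{l:exchange}
Let $a$ be an index of $H$ such that $x_a\in k$ and $\nabla x_a$ is infinite. Choose $b\in I$ with $|(\partial_bx_a)^\phi(0)|$ maximal, and put $I':=(I\setminus\{b\})\cup\{a\}$. Then there is a sheet $(J,I',k,\phi')$ of radius $R/4n$, lying over the given one, with $\phi'(0)=\phi(0)$.
\end{lemma}
\proof
Write $\nabla x_a=\lambda\cdot(\beta_i)_{i\in I}$, with $\lambda$ infinite, $\beta_b=1$ and $|\beta_i|\leq1$. By \eqref{e:tame}, applied to the $\partial_ix_a$, the function $\lambda^{-1}(x_a^\phi(s)-x_a^\phi(0))$ differs from $\sum\beta_is_i$ by an infinitesimal multiple of $R$. Apply Rouch\'e's theorem on the circle $|s_b|=R/2$. For $(s_i)_{i\in I'}$ in $\D(R/4n)^{I'}$, the equation $x_a^\phi(s)=x_a^\phi(0)+s_a$ has a unique solution $s_b$ inside this circle, and it depends holomorphically on the $s_i$. This defines $\phi'$, and (S1), (S2) hold.

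Let $x_e\in k$ have gradient $g=(g_i)$. Its new gradient has the entries $g_i-\beta_ig_b$ for $i\in I\setminus\{b\}$, and the entry $g_b/\lambda$ for the index $a$. Let $p:\C^I\to\C^{I\setminus\{b\}}\subset\C^{I'}$ be the projection with kernel $\C v_a$. The new gradient, divided by $\max(1,|g|)$, has standard part $p(v_e)$. So if $p(v_e)\neq0$, the new direction of $x_e$ is a non-zero multiple of $p(v_e)$.

Therefore, the new space $U'_{H'}$ contains $p(U_{H'})$, and the dimension drops by at most $1$. If $j(a)\in H'$, this space also contains $ds_a$ and there is no drop. If $j(a)\notin H'$ and $H'$ is tight, then $v_a\notin U_{H'}$ by Lemma \ref{l:tight} and again there is no drop. Thus, (S3) holds.
\endproof

\noindent
{\bf Solving a block.} We say that $H$ is {\it ready} if neither of the last two lemmas applies. This means that the coordinates of $z_H$ belong to $k$ and have finite gradients. Assume that this is the case and put $c:=\dim U_H$.

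Choose $I''\subset I$ such that the forms $ds_b$, $b\in I''$, span a complement of $U_H$. This set contains no index of $H$. Choose standard linear coordinates $s=(s',s'')$ such that $s''=(s_b)_{b\in I''}$ and the components of $ds'$ are a basis of $U_H$. There is an injective linear map $L:\C^c\to\E_H$ such that, for $s$ finite,
\begin{equation}\label{e:linear}
z_H^\phi(s)-z_H^\phi(0)\approx Ls'.
\end{equation}
Denote by $\F$ its image. We have $\dim\F_{H'}=\dim U_{H'}$ for $H'\subset H$. Let $k'$ be the algebraic closure of $k(y_H)$ in $K$.

\begin{lemma}\label{l:S3}
Suppose that $(J\cup H,I'',k',\phi')$ satisfies (S1) and (S2), and that the restriction of the tame map $\phi'$ to $k$ is $\phi(\sigma(s''),s'')$ with $\sigma$ holomorphic and infinitesimal. Then it is a sheet.
\end{lemma}
\proof
By Cauchy's inequality, $d\sigma(0)$ is infinitesimal. So if $x_e\in k$ and $v_e\notin U_H$, the new direction of $x_e$ is a non-zero multiple of the restriction of $v_e$ to $\{s'=0\}$. For $H'$ disjoint from $J\cup H$, we get $\dim U'_{H'}\geq\dim U_{H\cup H'}-\dim U_H$. By additivity of the transcendence degree, the new function $\Delta'$ satisfies $\Delta'(H')\geq\Delta(H\cup H')-\Delta(H)\geq0$.
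\endproof

\begin{proposition}\label{p:moving}
If $H$ is ready and $c>0$, then there is a sheet $(J\cup H,I'',k',\phi')$ lying over the given one.
\end{proposition}
\proof
We have $\F_j\neq0$ for every $j\in H$. This is clear if $H=\{j\}$. Otherwise, $\Delta(\{j\})>0$ by minimality, and this forces $U_{\{j\}}\neq0$ because $z_j$ is defined over $k$.

Let $W\subset\T_H$ be the locus of $y_H$ over $k$. It has dimension $d:=n_H-c$. We view it as a family of cycles $W_p$ over a small enough model of $k$. By (S3), the product of $\F$ with any component of $W_p$ is rotund. By Lemma \ref{l:rank}, $W_p$ is generically transverse to $\F$. Let $\Theta$ be the constant positive $(d,d)$-form on $\T_H$ induced by a volume form on $\E_H/\F$. Then $\int_{W_p}\Theta$ is positive, and it only depends on the homology class of $W_p$.

The Chow point of $W$ is a $k$-point of a projective space. So the cycles $W_{\phi(s)}$ have a standard part $W_\infty$ which is independent of $s$. It has the same homology class, and its support is the standard part of the set $W_{\phi(s)}$. Hence, some component $Z$ of $W_\infty$ satisfies $\int_Z\Theta>0$ and is generically transverse to $\F$.

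Choose an affine open subset of $\T_H$ meeting $Z$, and regular functions $u=(u_1,\ldots,u_d)$ on it, all defined over $k_0$, which are local coordinates at a general point of $Z$. Near such a point, $W_{\phi(0)}$ is a ramified cover of a polydisc in the variables $u$. So $u(y_H)$ is a transcendence basis of $k(y_H)$ over $k$. There is a non-zero $P_0\in k[u]$ such that the affine part of $W$ is finite and \'etale above $\{P_0\neq0\}$.

For a non-zero $P\in k[u]$, let $P^\flat\in\C[u]$ be the standard part of $P^\phi(0)$ divided by a coefficient of largest modulus. Let $\alpha$ be the standard part of $\pi(z_H^\phi(0))$ and let $\G$ be the closure of $\pi(\F)$. By Proposition \ref{p:linear}, there is a point $y_0\in Z\cap(\alpha+\G)$ with the following properties, where $u_0:=u(y_0)$:
\begin{enumerate}
\item[(1)] near $y_0$, the support of $W_\infty$ is a graph $y=\eta_\infty(u)$ transverse to $\F$;
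\item[(2)] $P^\flat(u_0)\neq0$ for every non-zero $P$ in the countable ring $k[u]$.
\end{enumerate}
By \eqref{e:linear}, the point $\pi(z_H^\phi(s))$ comes within any standard distance of $y_0$ for suitable finite $s$. By overspill, we can recentre so that $\pi(z_H^\phi(0))\approx y_0$.

Let $U$ be a small standard polydisc around $u_0$, on whose closure $P_0^\flat$ does not vanish. Take the holomorphic branch $\eta(s,u)\in W_{\phi(s)}$, defined on $\D(R)^I\times U$, which passes through a point of $W_{\phi(0)}$ infinitely close to $y_0$. All its values are infinitely close to the support of $W_\infty$. By (1) and connectedness, we have $\eta(s,u)\approx\eta_\infty(u)$ everywhere.

Consider the equation
\begin{equation}\label{e:block}
\eta(s',s'',u)=\pi\big(z_H^\phi(s',s'')\big)
\end{equation}
for $(s',u)$ in a small standard neighbourhood of $(0,u_0)$. It is uniformly infinitely close to the equation $\eta_\infty(u)=y_0+\pi(Ls')$ when $s''$ is finite. By overspill, this remains true for $s''$ in some polydisc of infinite radius. By (1), the limit equation has the non-degenerate solution $(0,u_0)$. So \eqref{e:block} has a unique solution $(s',u)\approx(0,u_0)$, which is non-degenerate and holomorphic in $s''$.

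By (2), this solution defines a tame map for $k(u)$. By Lemma \ref{l:extension}, its lift to $k(y_H)$ given by $\eta$, and a further lift to $k'$, are tame on a smaller polydisc. Property (S2) holds by construction. The non-degeneracy allows us to replace $ds',du$ by the forms $\omega_a$, for $a$ an index of $H$, in a basis of differentials. This gives (S1), and we conclude by Lemma \ref{l:S3}.
\endproof

When $c=0$, the value of $y_H$ is imposed on us. The following proposition describes the only way in which it can fail to be generic.

\begin{proposition}\label{p:frozen}
Assume that $H$ is ready and $c=0$, and let $\epsilon>0$. Then at least one of the following holds:
\begin{enumerate}
\item[(a)] there is a sheet $(J\cup H,I,k',\phi')$ lying over the given one;
\item[(b)] $J_0\subset J$, and $y_{J_0}^\phi(s)$ is $\epsilon$-sparse for some $s$.
\end{enumerate}
\end{proposition}
\proof
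We have $\td_k(y_H)=n_H$. So all singletons in $H$ are tight and $H=\{j\}$. The gradient of $z_j$ is infinitesimal. After reducing $R$, we can assume that $z_j^\phi(s)\approx z_j^\phi(0)$ for all $s$. The same is true for $z_J$, because $\pi(z_J^\phi)=y_J^\phi$ has constant standard part.

Let $\mathscr A$ be the coordinate ring of an affine open subset of $\T_j$, defined over $k_0$, which contains the standard part of $\pi(z_j^\phi(0))$. For $P\in k\otimes_{k_0}\mathscr A$, define the moderate holomorphic function
$$P^\phi(s):=P\big(\phi(s),\pi(z_j^\phi(s))\big).$$

\medskip\noindent
{\bf Claim.} After recentring, each $P^\phi$ either vanishes identically or satisfies $P^\phi(s)/P^\phi(0)\approx1$ for all $s$.

\medskip
Consider a smooth affine model of $k$ on which the forms in (S1) are a basis at every point. The image of $\phi$ is open in the set where $y_J=\pi(z_J)$ and where $z_J,z_j$ are close to their values at $\phi(0)$. This set, together with the function $\pi(z_j)$ on it, belongs to a fixed definable family. Indeed, $\pi(z)=\pi(z^0)+\pi(z-z^0)$, and we can treat $z^0$ and $\pi(z^0)$ as independent parameters. The number of isolated points in a definable family is bounded. So there is a standard integer $p$, depending on $P$, such that the restriction of $P^\phi$ to any complex line is constant or takes each value at most $p$ times.

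By Cartwright's theorem \cite[Th.\,2.3]{Hayman}, a function $g$ on the unit disc which takes each value at most $p$ times satisfies $\max_{|t|\leq1/2}|g|\leq C_p\max_{|t|\leq1/4}|g|$. We apply this on the lines through $0$. If $P^\phi\not\equiv0$, divide the function $t\mapsto P^\phi(Rt)$ by its supremum on $\D(1/4)^I$. The quotient is finite on $\D(1/2)^I$, and its standard part is a non-zero holomorphic function. Choose a standard point $t_0$ at which none of these countably many functions vanishes. The polydisc of centre $Rt_0$ and radius $\sqrt R$ satisfies the claim.

Let $\mathfrak p$ be the prime ideal of all $P$ such that $P^\phi(0)$ is negligible. If $\mathfrak p=0$, the claim gives a tame map for $k(y_j)$. It lifts to $k'$ by Lemma \ref{l:extension}. Properties (S1) and (S2) are clear, and Lemma \ref{l:S3} yields (a).

Assume now that $\mathfrak p\neq0$. Let $k''$ be the fraction field of $(k\otimes\mathscr A)/\mathfrak p$. It contains $k$, and $d:=\td_kk''$ is less than $n_j$. Extend the derivations $\partial_b$ to $k\otimes\mathscr A$ by requiring that they annihilate the $\omega_a$ with $j(a)=j$. They still correspond to $\partial/\partial s_b$. By the claim and Cauchy's inequality, they preserve $\mathfrak p$. So $k''$ carries $|I|$ independent derivations which annihilate $\omega_a$ for every index $a$ of $J\cup\{j\}$. The rank of these forms on $k''$ is therefore at most $\td_{k_0}k''-|I|=n_J+d$.

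For $Q\subset J\cup\{j\}$, denote by $\tau(Q)$ the transcendence degree over $k_0$ of the image of $(z_Q,y_Q)$ in $k''$. By Lemma \ref{l:rank}, there is a set $Q$ such that
\begin{equation}\label{e:defect}
\tau(Q)-n_Q\leq d-n_j<0.
\end{equation}
By definition of $\mathfrak p$, the number $\tau(Q)$ is the transcendence degree of the point $(z_Q^\phi(0),\pi(z_Q^\phi(0)))$ modulo negligible elements. So Proposition \ref{p:schanuel} allows us to replace $Q$ by a subset which still satisfies \eqref{e:defect} and for which $\pi(z_Q^\phi(0))$ is $\epsilon$-sparse.

If $Q$ were contained in $J$, we would have $\tau(Q)=\dim V_Q\geq n_Q$. Hence $Q=Q_0\cup\{j\}$ with $Q_0\subset J$. The tuple $(z_{Q_0},y_{Q_0},z_j)$ is defined over $k$, so its transcendence degree over $k_0$ is at most $\tau(Q)-d$. By \eqref{e:defect},
$$\td_{k_0}(z_{Q_0},y_{Q_0},z_j)\leq n_{Q_0}.$$
If $Q_0$ is empty, then $z_j$ is constant on $V$ and $\dim V_{\{j\}}=n_j$. This gives $J_0=\{j\}$ and contradicts the freeness of $V_{J_0}$. So $Q_0$ is non-empty and $\dim V_{Q_0}=n_{Q_0}$. By (H1), we have $J_0\subset Q_0$, and (b) follows.
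\endproof

\section{Existence of generic solutions}\label{s:proof}

We can now prove the following form of the main result.

\begin{theorem}\label{t:core}
If $V$ satisfies (H0) and (H1), then the graph of $\pi$ meets every non-empty Zariski open subset $V^0$ of $V$.
\end{theorem}

We choose $k_0$ so that $V$ and $V^0$ are defined over $k_0$. Starting from any sheet with $J^c\neq\varnothing$, we can choose a minimal non-empty tight set, apply Lemma \ref{l:add} or Lemma \ref{l:exchange} if it is not ready, and repeat. This process stops. Indeed, the first lemma increases $\td_{k_0}k$. The second one keeps $k$ and $\phi(0)$ unchanged, and multiplies by an infinite number the Jacobian of $(x_b)_{b\in I}$ with respect to any earlier system of coordinates. So the same set $I$ cannot appear twice in a series of exchanges. We end with a sheet having a ready block.

The remaining task is to exclude the alternative (b) in Proposition \ref{p:frozen}. This is done once and for all, before solving the first block.

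\begin{proposition}\label{p:start}
We can choose the infinite integer $r$, a number $\epsilon>0$ and a sheet with $J=\varnothing$ having the following property. If a sheet $(J',I',k',\phi')$ lies over it and $J_0\subset J'$, then no value of $y_{J_0}^{\phi'}$ is $\epsilon$-sparse.
\end{proposition}
\proof
Take first any infinite $r$ and run the above process from the initial sheet. As long as $J=\varnothing$ and $I$ consists of indices of $J_0$, the set $J_0$ is tight. So we can always choose the minimal tight set inside $J_0$. We obtain a sheet $(\varnothing,I,k,\phi)$ with a ready block $H\subset J_0$. We can take its radius to be $r^\kappa$ for a rational number $\kappa>0$.

The numbers $f^\phi(0)$ are algebraic over $\C(r)$, and $\phi$ is a branch of the inverse of the algebraic map $(x_b)_{b\in I}$. So $\phi$ is a semi-algebraic function of $(r,s)$. The conditions \eqref{e:tame} and the values of the directions are expressed by families of semi-algebraic conditions on $r$ with real coefficients. All infinite positive numbers satisfy the same such conditions. We may therefore replace $r$ by any other infinite integer without changing the data $H,c,L,\F$ of \eqref{e:linear}.

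By Puiseux's theorem, after decreasing $\kappa$, the gradient of $z_H$ differs from its standard part by $O(r^{-\kappa})$. By the Schwarz lemma, we also have $f^\phi(s)/f^\phi(0)=1+O(|s|r^{-\kappa})$ for every non-zero $f\in k$. Fix an integer $N$ with $N\kappa\geq2n+3$. We will take $r=\rho^N$, where $\rho$ is an infinite integer. Then
\begin{equation}\label{e:precise}
z_H^\phi(s)=z_H^\phi(0)+Ls'+O(\rho^{-2n-1})\qquad\text{for }|s|\leq\rho.
\end{equation}

For a finite vector $e$, let $D_i$ be the polydisc of centre $i\rho^{1/2}e$ and radius $\rho^{1/4}$, where $i$ is an integer with $1\leq i\leq\rho^{1/4}$. Define
$$\Lambda_i:=\pi(z_H^\phi(D_i))\quad\text{if }c<n_H\qquad\text{and}\qquad\Lambda_i:=y_H^\phi(D_i)\quad\text{if }c=n_H.$$
In the second case, $y_H$ is defined over $k$ since $\Delta(H)=0$. We show that, for suitable $\rho$ and $e$, the mutual distances of the sets $\Lambda_i$ are at least $r^{-C}$ for some constant $C$.

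\medskip\noindent
{\bf Case 1.} Assume that $c=0$ or $c=n_H$. Here $\rho$ is arbitrary. If $c=0$, let $f$ be a non-constant coordinate of $z_H$. If $c=n_H$, let $f$ be a non-constant coordinate of $y_H$ in an affine chart over $k_0$ containing the standard part of $y_H^\phi$. Such functions exist because $V_{J_0}$ is free.

Since $J=\varnothing$, some $\partial_bf$ is non-zero. So $\nabla f$ is not negligible. Let $e$ be the coordinate vector corresponding to a largest entry of $\nabla f$. By \eqref{e:tame}, the mutual distances of the sets $f^\phi(D_i)$ are at least $|\nabla f|$. This gives the assertion for $c=n_H$. For $c=0$, note that $z_H^\phi$ only varies infinitesimally by \eqref{e:precise}, and that $\pi$ is a local isometry.

\medskip\noindent
{\bf Case 2.} Assume that $0<c<n_H$. We have seen that $\F_j\neq0$ for all $j\in H$. Hence, $\pi(\F)$ is not an abelian subvariety and is not closed. By Lemma \ref{l:scale} for $\T_H$, we can choose an infinite $\rho$ such that $\dim_\R M_\rho<2c$. Choose a finite vector $e=(e',0)$ such that $Le'$ is a unit vector orthogonal to $M_\rho$ for the real scalar product.

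Suppose that $s\in D_i$ and $t\in D_{i'}$, with $i\neq i'$, give points of $\Lambda_i$ and $\Lambda_{i'}$ at distance at most $\rho^{-2n-1}$. By \eqref{e:precise}, there is a period $\gamma$ at distance $O(\rho^{-2n-1})$ from $L(s'-t')$. Since $|s-t|=O(\rho^{3/4})$, we have $\gamma\in M_\rho$. But the scalar product of $\gamma$ with $Le'$ is $(i-i')\rho^{1/2}+O(\rho^{1/4})$, which is not zero. This is a contradiction.

\medskip
Put $\epsilon:=1/(8N)$. If $S\subset{}^*\E_H$ is an arithmetic set of cardinality at most $r^\epsilon=\rho^{1/8}$, then at most $\rho^{1/8}$ of the sets $\Lambda_i$ come within $r^{-C}/3$ of $\pi(S)$. There are countably many such $S$. By saturation, there is an index $i$ such that $\Lambda_i$ contains no $\epsilon$-sparse point. We recentre the sheet on $D_i$.

For a sheet as in the statement, all values of $y_H^{\phi'}$ belong to $\Lambda_i$. Since a projection of an $\epsilon$-sparse point is $\epsilon$-sparse, the proposition follows.
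\endproof

\proof[{\bf End of the proof of Theorem \ref{t:core}}]
Start from the sheet given by Proposition \ref{p:start}. As long as $J^c\neq\varnothing$, we produce a ready block and solve it with Proposition \ref{p:moving} or Proposition \ref{p:frozen}. Every sheet obtained lies over the starting one. So the alternative (b) never occurs.

After at most $m$ blocks, we have $J=\{1,\ldots,m\}$ and $k=K$. Then $\phi(0)$ is a point of ${}^*V$ which is generic over $k_0$ and satisfies $y=\pi(z)$. In particular, it belongs to ${}^*V^0$. By the transfer principle, $V^0$ meets the graph of $\pi$.
\endproof

\proof[{\bf Proof of Theorem \ref{t:main-1}}]
Pull $V$ back by an isogeny and take an irreducible component. Freeness and rotundity are preserved, so we can assume that $\T$ is a product as in the notation. Let $V^0$ be a non-empty Zariski open subset of $V$. We show by induction on $m$ that it meets the graph of $\pi$.

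If $\dim V>n$, a general hyperplane section of $V$ in a projective embedding is irreducible and meets $V^0$. If a given projection of $V$ has dimension $q$, the same projection of the section has dimension $\min(q,\dim V-1)$. Only finitely many projections are involved, so the section is free and rotund. We can therefore assume that $\dim V=n$.

By submodularity, the family of sets $J$ with $\dim V_J=n_J$ is stable under unions and intersections. Let $J_0$ be a minimal non-empty member, and let $J_1$ be the largest member disjoint from $J_0$. Every member either contains $J_0$ or is contained in $J_1$.

Let $V'\subset\E_{J_1^c}\times\T_{J_1^c}$ be an irreducible component of a general fibre of $V\to V_{J_1}$. It meets $V^0$, and for $H\subset J_1^c$ we have
$$\dim V'_H=\dim V_{H\cup J_1}-n_{J_1}.$$
So $V'$ satisfies (H0), and every non-empty $H$ with $\dim V'_H=n_H$ contains $J_0$. Moreover, $V'_{J_0}$ is contained in $V_{J_0}$ and has the same dimension. So these two varieties are equal, and $V'$ satisfies (H1).

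If $J_1$ is empty, then $V'=V$. Otherwise, $V_{J_1}$ is free and rotund and involves fewer than $m$ factors. By induction, we can choose the general fibre above a point with $y_{J_1}=\pi(z_{J_1})$. In both cases, Theorem \ref{t:core} applied to $V'$ gives the result.
\endproof

\proof[{\bf Proof of Theorem \ref{t:main-2}}]
The variety $X\times W$ is free. If it is rotund, then so is $X\times(\alpha-W)$ for every $\alpha\in\T$. Theorem \ref{t:main-1} gives $\alpha\in\pi(X)+W$ and, when applied to $X\times W$, the two density statements. If $X\times W$ is not rotund, the image of $\pi(X)+W$ in some quotient $\T/B$ has measure zero.
\endproof

\noindent
{\bf The case of a repeated factor.} Let $\T$ be the square of an elliptic curve, and let $\F$ and $W$ be the diagonals of $\E$ and $\T$. The inequalities $\dim\F_J+\dim W_J\geq n_J$ hold for all $J$, but $\F$ is tangent to $W$. So, with a repeated factor, (S3) would have to be imposed for all quotients of $\T$. The spaces of directions then no longer add up. For $\lambda$ infinite, two coordinates with gradients $(\lambda,0)$ and $(\lambda,1)$ have the same direction, whereas their difference has a new one. The proof of Lemma \ref{l:tight} breaks down, and we do not know a substitute for it.

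\begin{thebibliography}{99}

\bibitem{As} V. Aslanyan, Modular Existential Closedness. Preprint (2026), arXiv:2610.35409.

\bibitem{AKM} V. Aslanyan, J. Kirby and V. Mantova, A geometric approach to some systems of exponential equations. {\it Int. Math. Res. Not.} (2023), no. 5, 4046--4081.

\bibitem{Ax} J. Ax, Some topics in differential algebraic geometry I: Analytic subgroups of algebraic groups. {\it Amer. J. Math.} {\bf 94} (1972), 1195--1204.

\bibitem{BK} M. Bays and J. Kirby, Pseudo-exponential maps, variants, and quasiminimality. {\it Algebra Number Theory} {\bf 12} (2018), 493--549.

\bibitem{BP} E. Bombieri and J. Pila, The number of integral points on arcs and ovals. {\it Duke Math. J.} {\bf 59} (1989), 337--357.

\bibitem{BM} W. D. Brownawell and D. Masser, Zero estimates with moving targets. {\it J. Lond. Math. Soc.} {\bf 95} (2017), 441--454.

\bibitem{DV} T.-C. Dinh and D.-V. Vu, Algebraic flows on commutative complex Lie groups. {\it Comment. Math. Helv.} {\bf 95} (2020), 421--460.

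\bibitem{vdD1} L. van den Dries, A generalization of the Tarski--Seidenberg theorem, and some nondefinability results. {\it Bull. Amer. Math. Soc.} {\bf 15} (1986), 189--193.

\bibitem{vdD2} L. van den Dries, {\it Tame topology and o-minimal structures}. Cambridge Univ. Press, 1998.

\bibitem{vdDL} L. van den Dries and A. Lewenberg, $T$-convexity and tame extensions. {\it J. Symbolic Logic} {\bf 60} (1995), 74--102.

\bibitem{Ga1} F. Gallinaro, Solving systems of equations of raising-to-powers type. arXiv:2103.15675.

\bibitem{Ga2} F. Gallinaro, Exponential sums equations and tropical geometry. {\it Selecta Math.} {\bf 29} (2023), Paper No. 49.

\bibitem{Go} R. Goldblatt, {\it Lectures on the hyperreals}. Springer, 1998.

\bibitem{Ha} P. Habegger, Diophantine approximations on definable sets. {\it Selecta Math.} {\bf 24} (2018), 1633--1675.

\bibitem{HP} P. Habegger and J. Pila, O-minimality and certain atypical intersections. {\it Ann. Sci. \'Ec. Norm. Sup\'er.} {\bf 49} (2016), 813--858.

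\bibitem{Hayman} W. K. Hayman, {\it Multivalent functions}. Second edition, Cambridge Univ. Press, 1994.

\bibitem{Kirby} J. Kirby, The theory of the exponential differential equations of semiabelian varieties. {\it Selecta Math.} {\bf 15} (2009), 445--486.

\bibitem{MM} V. Mantova and D. Masser, Polynomial-exponential equations -- some new cases of solvability. {\it Proc. Lond. Math. Soc.} {\bf 129} (2024); arXiv:2303.05592.

\bibitem{PS} Y. Peterzil and S. Starchenko, Algebraic and o-minimal flows on complex and real tori. {\it Adv. Math.} {\bf 333} (2018), 539--569.

\bibitem{PW} J. Pila and A. J. Wilkie, The rational points of a definable set. {\it Duke Math. J.} {\bf 133} (2006), 591--616.

\bibitem{Rado} R. Rado, A theorem on independence relations. {\it Quart. J. Math.} {\bf 13} (1942), 83--89.

\bibitem{UY} E. Ullmo and A. Yafaev, Algebraic flows on abelian varieties. {\it J. Reine Angew. Math.} {\bf 741} (2018), 47--66.

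\bibitem{Zilber} B. Zilber, Pseudo-exponentiation on algebraically closed fields of characteristic zero. {\it Ann. Pure Appl. Logic} {\bf 132} (2005), 67--95.

\end{thebibliography}

\end{document}
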